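# Permuting with a Constant Number of Words in the Read-Only and the Restore Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given read-only access to a permutation $\pi$ of $[1..n]$, but not to its inverse, we present a deterministic algorithm that finds one element of each cycle of $\pi$, and thereby rearranges an array according to $\pi$, in $O(n\lg n)$ time with $O(1)$ words of space. With $O(S)$ bits, where $\lg n\le S\le n$, the time becomes $O(n\lg(2n/S))$. We prove that this trade-off is optimal for finding the cycles, even with randomization. If the array storing $\pi$ is rewritable, we permute by $\pi$, or invert $\pi$, in $O(n)$ time with $O(1)$ words. For both problems, the best earlier deterministic bound with $O(1)$ words that we know of is $O(n^{1+\epsilon})$.

## 1 Introduction

Rearranging an array without a second copy is a basic step of in-place algorithms. Given an array $D[1..n]$ of items and a permutation $\pi$ of $[1..n]$, the **permuting problem** asks to move the item of cell $i$ to cell $\pi(i)$, for every $i$. In the related **inversion problem**, an array stores $\pi$ and has to be replaced by the array of $\pi^{-1}$. These tasks arise, for instance, when transposing a matrix, when reordering records after sorting their indices, and when turning a suffix array into its inverse.

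With $n$ additional bits marking the visited cells, both problems can be solved in linear time by processing one cycle after another [15]. Without the marks, it is hard to tell whether a cycle has already been processed. Knuth [14] analyzed the algorithm that walks from each element until it meets a smaller one or returns to its start. It takes $O(n\lg n)$ time on average, but quadratic time in the worst case.

Fich, Munro and Poblete [9] achieved $O(n\lg n)$ worst-case time with $O(\lg n)$ words. They could reduce the space to $O(1)$ words only when $\pi^{-1}$ is available too. For inversion, El-Zein, Munro and Robertson [8] obtained $O(n\lg n)$ time with $O(\lg n)$ words, and Guśpiel [11] obtained $O(n^{3/2})$ time with $O(1)$ words. The fastest deterministic algorithms with $O(1)$ words known to us are due to Dudek, Gawrychowski and Pokorski [6]. They solve both problems in $O(n^{1+\epsilon})$ time for every constant $\epsilon>0$. This leaves open whether $O(n\lg n)$ time is possible with $O(1)$ words, and whether it can be improved. We answer the first question positively. The answer to the second depends on whether $\pi$ may be overwritten.

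### 1.1 Computational Model

We write $\lg$ for the binary logarithm, and use a word RAM with words of $\Theta(\lg n)$ bits. Items can be moved but not inspected, and each takes between one bit and $O(1)$ words. Reported elements go to a write-only stream. We consider two ways of accessing $\pi$.

- In the **read-only model**, an oracle returns $\pi(x)$ in constant time. Our algorithms have no oracle for $\pi^{-1}$, whereas our lower bound allows one.
- In the **restore model** [3], an array $A[1..n]$ stores $\pi$. It may be changed, provided that it finally holds $\pi$ again (or $\pi^{-1}$, if inversion is the task). Every cell must hold a value of $[1..n]$ at all times, so there is no spare bit.

The **cycle leader problem** asks to report exactly one element of each cycle. A permuting algorithm is **direct** if each item that it moves goes from its initial cell into the working space, and from there into its vacated target cell.

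### 1.2 Algorithm Outline and Our Results

We borrow the parsing viewpoint of the sparse suffix sorting algorithm of Fischer, I and Köppl [10]. It uses a locally consistent parsing [4], in which the *landmarks* delimiting the blocks depend only on nearby characters. The lower levels of the parse tree can therefore be discarded and recomputed from the text when needed. What remains is stored by overwriting redundant parts of the input, which is restored in the end.

We regard a cycle as a circular string of distinct characters that can only be read forwards. The algorithm of Fich et al. then becomes a parsing: the landmarks of each level are the local minima among the landmarks of the level below. Moving along one level involves all lower levels, each of which costs a word.

We discard *all* lower levels. To make this possible, we define the landmarks of height $h$ directly by the surrounding of radius $2^h-1$ in the input. Finding the next landmark then takes $O(1)$ words, and time linear in the distance to it.

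**Theorem 1.** *In the read-only model, for every integer $S$ with $\lg n\le S\le n$, the cycle leader problem and the permuting problem can be solved deterministically in $O(n\lg(2n/S))$ time with $O(S)$ bits of working space. In particular, $O(n\lg n)$ time suffices with $O(1)$ words.*

Our landmarks are the survivors of the election of Hirschberg and Sinclair [12] on bidirectional rings. Shifting candidates forwards to avoid looking backwards goes back to Dolev, Klawe and Rodeh [5] and to Peterson [16], and is also used in [9]. Dudek et al. [6] use local minima of wide surroundings, but on a constant number of nested levels. What is new here is a way of moving from landmark to landmark that keeps no state per level.

The trade-off of Theorem 1 cannot be improved:

**Theorem 2.** *Let $\lg n\le S\le n$. Consider a randomized algorithm in the read-only model that uses $S$ bits, may query both $\pi$ and $\pi^{-1}$, and succeeds with probability at least $1/2$ on every input. If it solves the cycle leader problem, or is a direct algorithm for the permuting problem, then it needs $\Omega(n\lg(2n/S))$ time.*

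Theorem 2 does not cover permuting algorithms that park items in intermediate cells of $D$. It also does not apply once the input may be overwritten, in which case the logarithmic factor disappears:

**Theorem 3.** *In the restore model, the cycle leader problem, the permuting problem and the inversion problem can be solved deterministically in $O(n)$ time with $O(1)$ words of working space.*

### 1.3 Relationship Between Permuting and Cycle Leaders

The read-only algorithms in Figure 1 all rest on the following standard reduction.

**Observation 4.** *A read-only algorithm for the cycle leader problem yields a direct permuting algorithm at the cost of $O(n)$ additional time and $O(1)$ additional words.*

*Proof.* When $x$ is reported, take the item out of cell $x$. Visit $\pi(x),\pi^2(x),\dots$ and exchange the held item with the content of each visited cell, until cell $x$ is filled again. This handles each cycle once, in time linear in its length. ∎

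| Problem | Time | Space in bits | Remark | Ref. |
|---|---|---|---|---|
| Permuting, read-only $\pi$ | $O(n^2/S)$ | $O(S)$ | | [9] |
| | $O(n\lg n)$ | $O(\lg^2 n)$ | | [9] |
| | $O(n\lg n)$ | $O(\lg n)$ | needs $\pi^{-1}$ | [9] |
| | $O(n^{1+\epsilon})$ | $O(\lg n)$ | | [6] |
| | $O(n\lg(2n/S))$ | $O(S)$ | any $S\in[\lg n, n]$ | Thm. 1 |
| Inversion | $O(n\lg n)$ | $O(\lg^2 n)$ | | [8] |
| | $O(n^{3/2})$ | $O(\lg n)$ | | [11] |
| | $O(n^{1+\epsilon})$ | $O(\lg n)$ | | [6] |
| | $O(n)$ | $O(\lg n)$ | | Thm. 3 |

*Figure 1: Deterministic worst-case bounds.*

### 1.4 Outline of this Article

Section 2 defines the landmarks and shows how to recompute them. Section 3 uses them to find cycle leaders, first with $O(1)$ words and then with more space, which proves Theorem 1. Section 4 turns to the restore model and proves Theorem 3. Appendix A contains the proof of Theorem 2.

### 1.5 Preliminaries

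The interval $[a..b]$ consists of the integers from $a$ to $b$. For an integer $d$, we call $\pi^d(x)$ the element at **offset** $d$ from $x$. Negative offsets occur only in the analysis. We identify a cycle $C$ with its set of elements.

A **rank query** on a bit vector of length $N\le n$ asks for the number of ones in a prefix. It can be answered in constant time with $O(N+\lg n)$ bits after $O(N)$ preprocessing time [13]. For this space bound it suffices to store the answer at every $\lceil(\lg N)/2\rceil$-th position, together with a table for all bit strings of that length.

## 2 Locally Consistent Parsing of Cycles

We first collect the properties of the landmarks, and then show how to find them by reading forwards only.

### 2.1 Landmarks

For an integer $h\ge0$, an element $x$ is an **$h$-landmark** if $x\le\pi^d(x)$ for all $d$ with $|d|<2^h$. Three facts follow from this definition:

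- Every element is a $0$-landmark.
- Every $(h+1)$-landmark is an $h$-landmark.
- The minimum of a cycle $C$ is an $h$-landmark for all $h$, and it is the only one on $C$ if $2^h\ge|C|$.

Let $\operatorname{top}(C)$ be the smallest $h$ for which $C$ has exactly one $h$-landmark. For an $h$-landmark $x$, let $\operatorname{gap}_h(x)$ be the smallest $d\ge1$ such that $\pi^d(x)$ is an $h$-landmark, and call this landmark $\operatorname{next}_h(x)$. The map $\operatorname{next}_h$ permutes the $h$-landmarks of $C$ cyclically, and their gaps sum to $|C|$.

**Lemma 5.** *Let $C$ be a cycle and $h\le\operatorname{top}(C)$. Then $|C|\ge2^h$, and every $h$-landmark $x$ of $C$ satisfies $\operatorname{gap}_h(x)\ge2^h$.*

*Proof.* Two distinct $h$-landmarks cannot be fewer than $2^h$ steps apart, since each would have to be smaller than the other. This proves both claims for $h<\operatorname{top}(C)$.

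For $h=\operatorname{top}(C)$, the only gap equals $|C|$. If $h=0$, then $|C|\ge1$. Otherwise $C$ has at least two $(h-1)$-landmarks, so $|C|\ge2\cdot2^{h-1}$. ∎

In particular, $\operatorname{top}(C)\le\lg|C|$.

### 2.2 Recomputing Landmarks

We cannot test whether a given element is a landmark, because half of its surrounding lies behind it. We can, however, test an element that is far enough ahead of us.

**Lemma 6.** *Given $x$, $h$ and an offset $d$ with $2^h-1\le d\le 2n$, we can decide whether $\pi^d(x)$ is an $h$-landmark in $O(d+1)$ time with $O(1)$ words.*

*Proof.* Walk from $x$ to $z:=\pi^d(x)$. Then walk from $x$ again, and compare $z$ with the elements at the offsets $[d-2^h+1..d+2^h-1]$. These offsets lie in $[0..2d]$. ∎

The next lemma replaces the stack used in [9].

**Lemma 7.** *Given an $h$-landmark $x$ on a cycle $C$ with $h\le\operatorname{top}(C)$, we can compute $\operatorname{next}_h(x)$ and $\operatorname{gap}_h(x)$ in $O(\operatorname{gap}_h(x))$ time with $O(1)$ words.*

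*Proof.* Let $b:=2^h$. For $j\ge1$, let block $j$ consist of the elements at the offsets $[jb..(j+1)b-1]$ from $x$. By Lemma 5, the elements of a block are distinct, and $\operatorname{gap}_h(x)\ge b$. Any two elements of a block are fewer than $b$ steps apart. Hence only the minimum of a block can be an $h$-landmark.

We examine the blocks $j=1,2,\dots$ in order while maintaining $p:=\pi^{(j-1)b}(x)$. For block $j$, we walk from $p$ to find the offset $e\in[b..2b-1]$ that minimizes $\pi^e(p)$, and apply Lemma 6 to $p$, $h$ and $e$. If the test succeeds, we return $\pi^e(p)$ and $(j-1)b+e$. Otherwise we advance $p$ by $b$ steps.

Each block takes $O(b)$ time, and we stop at block $\lfloor\operatorname{gap}_h(x)/b\rfloor$. ∎

## 3 Cycle Leaders in the Read-Only Model

### 3.1 Abstract Algorithm

For $s=1,\dots,n$ we execute one **run**. Its state is a pair $(x,h)$ in which $x$ is an $h$-landmark, and it starts with $(s,0)$. A run applies the following rules repeatedly.

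> **Rule 1:** Compute $y:=\operatorname{next}_h(x)$. If $y=x$, report $x$ and end the run.
>
> **Rule 2:** Compute $z:=\operatorname{next}_h(y)$. If $z$ is not an $(h+1)$-landmark, end the run.
>
> **Rule 3:** Continue with the state $(z,h+1)$.

Moving by two landmarks makes the test in Rule 2 possible. The offset of $z$ from $x$ is $\operatorname{gap}_h(x)+\operatorname{gap}_h(y)$, which is at least $2^{h+1}$ by Lemma 5. Hence Lemma 6 applies with height $h+1$.

**Example.** On the cycle $(5\;2\;7\;4\;8\;1\;6\;3)$, the $1$-landmarks are $2,4,1,3$, the $2$-landmarks are $2,1$, and the only $3$-landmark is $1$. The run of $s=3$ has the states $(3,0),(2,1),(1,2),(1,3)$ and reports $1$. The run of $s=4$ has the states $(4,0),(1,1),(2,2)$ and then ends by Rule 2.

**Lemma 8.** *Let $C$ be a cycle and $h\le\operatorname{top}(C)$.*

*(a) For each $h$-landmark $x$ of $C$, exactly one run reaches the state $(x,h)$.*

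*(b) All runs together spend $O(|C|)$ time in these states.*

*Moreover, no run on $C$ exceeds the height $\operatorname{top}(C)$, and exactly one element of $C$ is reported, namely its minimum.*

*Proof.* We show (a) by induction. It holds for $h=0$. Suppose that it holds for some $h<\operatorname{top}(C)$. Since $C$ has at least two $h$-landmarks, Rule 1 ends no run at this height. The map $\operatorname{next}_h\circ\operatorname{next}_h$ is a bijection on the $h$-landmarks of $C$, so each of them takes the role of $z$ in exactly one run. Among them are all $(h+1)$-landmarks of $C$, and precisely these pass Rule 2. This gives (a) for $h+1$.

At height $\operatorname{top}(C)$ a single run is left. Its element is $\min C$, which Rule 1 reports.

By Lemmas 6 and 7, the state $(x,h)$ costs $O(\operatorname{gap}_h(x)+\operatorname{gap}_h(\operatorname{next}_h(x)))$ time. Summing over all $h$-landmarks of $C$ counts every gap twice, which gives (b). ∎

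No information is kept from one run to the next, apart from $s$. Since $\operatorname{top}(C)\le\lg|C|$, we obtain:

**Corollary 9.** *The minima of all cycles can be reported with $O(1)$ words in $O(\sum_C|C|\lg(2|C|))=O(n\lg n)$ time.*

### 3.2 Cycle Leaders with More Working Space

With more space, we stop the runs at a height where the landmarks are sparse enough to be marked.

*Proof of Theorem 1.* Let $b:=\lceil n/S\rceil$ and $\eta:=\lceil2\lg b\rceil$. We interrupt every run as soon as it reaches a state $(x,\eta)$, and call $x$ a **survivor**. By Lemma 8, a cycle $C$ with $\operatorname{top}(C)<\eta$ is reported as before and has no survivor. Every other cycle has at least one survivor, and by Lemma 5 at most $|C|/2^\eta$ of them. Hence there are at most $n/b^2$ survivors.

Divide $[1..n]$ into $\lceil n/b\rceil\le S$ buckets of at most $b$ consecutive integers. We execute all runs twice.

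In the first pass we report nothing, and record in a bit vector which buckets contain a survivor. We then allocate one cleared flag for each integer in these buckets, which takes at most $(n/b^2)\,b\le S$ bits. A rank query on the bit vector locates the flag of an integer in constant time.

In the second pass, Rule 1 reports as usual. When a run yields a survivor whose flag is clear, we report the survivor, traverse its cycle, and set the flags of all elements of that cycle that have one. A survivor whose flag is set is ignored. Thus each cycle with survivors is reported and traversed exactly once.

By Lemma 8(b), both passes take $O(n(1+\eta))=O(n\lg(2n/S))$ time. The space is $O(S)$ bits. Observation 4 gives the claim for the permuting problem. ∎

## 4 Permuting in Array Space

If $A$ is rewritable, we can store the outcome of a walk in place of the pointer at which it started. Later walks then skip what earlier walks have seen. We need a structure that fits into the cells of $A$ and from which $\pi$ can be restored.

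### 4.1 Overwriting the Permutation

For an element $x$, let $c(x):=\pi^d(x)$ for the smallest $d\ge1$ with $\pi^d(x)\ge x$. Then $c(x)=x$ if $x$ is the maximum of its cycle, and otherwise $c(x)$ is the next larger element along the cycle. This is a cyclic form of the nearest larger values studied in [1]. We compute it by following pointers that are already known, as is usual for arrays.

> **Rule 4:** For $x=1,\dots,n$: set $y:=A[x]$; while $y<x$, set $y:=A[y]$; finally set $A[x]:=y$.

**Lemma 10.** *Rule 4 takes $O(n)$ time and ends with $A[x]=c(x)$ for all $x$.*

*Proof.* By induction, when $x$ is processed we have $A[y]=c(y)$ for $y<x$, and $A[x]=\pi(x)$. The inner loop maintains the following invariant: all elements strictly between $x$ and $y$ on the cycle are smaller than both $x$ and $y$.

The invariant holds for $y=\pi(x)$. If $y<x$, then $y$ is not the maximum of the cycle, so $c(y)>y$. The step from $y$ to $c(y)$ skips only elements smaller than $y$. In particular it does not skip $x$, and it preserves the invariant. Hence the loop ends with $y=c(x)$.

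Whenever the loop body is executed for a value $y$, the invariant says that $x$ is the nearest larger element *preceding* $y$ on the cycle. Thus $y$ determines $x$. Since $y$ increases strictly within one loop, the body is executed at most $n$ times in total. ∎

### 4.2 Restoring the Permutation

The values $c(x)$ describe a sequence of swaps, like the one drawn in the classical shuffling algorithm [7]. We execute these swaps in the array that stores them.

> **Rule 5:** For $x=n,\dots,1$: set $y:=A[x]$; set $A[x]:=x$; swap $A[x]$ and $A[y]$.

**Lemma 11.** *If $A[x]=c(x)$ for all $x$, then Rule 5 turns $A$ into $\pi^{-1}$ in $O(n)$ time.*

*Proof.* Let $\pi_x$ be the permutation of $[x..n]$ obtained by deleting all elements smaller than $x$ from the cycles of $\pi$. Then $\pi_x(x)=c(x)$. We show that $A[x..n]$ stores $\pi_x^{-1}$ after step $x$.

Since $c(x)\ge x$, no step changes a cell to the left of its own. Hence step $x$ reads $y=c(x)$. If $y=x$, then $\pi_x$ is $\pi_{x+1}$ with the additional fixed point $x$, and the claim holds.

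Otherwise, let $p:=\pi_x^{-1}(x)$. The permutation $\pi_x$ arises from $\pi_{x+1}$ by replacing the arc $p\to y$ with $p\to x\to y$. By induction, $A[y]=p$ before the step. Afterwards $A[x]=p$ and $A[y]=x$, as required. ∎

**Example.** The cycle of Section 3.1 is stored as $A=[6,7,5,8,2,3,4,1]$. Rule 4 gives $[6,7,5,8,7,7,8,8]$, and Rule 5 gives the inverse $[8,5,6,7,3,1,2,4]$.

*Proof of Theorem 3.* Rules 4 and 5 use $O(1)$ words and write only values of $[1..n]$. By Lemmas 10 and 11, they solve the inversion problem in $O(n)$ time. Inverting a second time restores $\pi$. Between the two rules of the first inversion, the elements with $A[x]=x$ are exactly the cycle maxima, which solves the cycle leader problem.

To permute $D$, we also swap $D[x]$ and $D[y]$ in each step of Rule 5 during the first inversion. Cell $x$ takes part in no swap before step $x$, in which $A[x]$ is first set to $x$. Hence these swaps turn the identity array into $\pi^{-1}$. Applied to $D$, they leave the initial item of cell $\pi^{-1}(i)$ in cell $i$, for every $i$. ∎

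## 5 Conclusion

In the read-only model, finding cycle leaders takes $\Theta(n\lg(2n/S))$ time over the whole range from $O(1)$ words to $n$ bits. Neither randomization nor an oracle for $\pi^{-1}$ improves this bound. In the restore model, the same task, as well as permuting and inversion, takes linear time with $O(1)$ words. Thus the right to overwrite $\pi$ saves a factor of $\Theta(\lg n)$, even against read-only algorithms with $n^{1-\epsilon}$ bits.

Some questions remain. We do not know whether a read-only algorithm can permute in $o(n\lg n)$ time with $O(1)$ words by moving items through intermediate cells. Corollary 9 also computes the number of cycles and the sign of $\pi$, but our lower bound says nothing about these values, since all our hard inputs have the same cycle lengths. Finally, we leave open whether Theorem 3 extends from $\pi^{-1}$ to the arbitrary powers considered in [8].

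## A A Lower Bound on the Time for Finding Cycle Leaders

We follow the scheme of Borodin and Cook [2]: we cut the computation into short phases, and show that no starting configuration makes much progress within one phase. Our hard input spreads half of its elements evenly over $k$ cycle lengths. A walk of length $r$ then closes a cycle of that length with probability only $O(1/k)$. The other half forms one long cycle, which makes it risky to report an element whose cycle has not been closed.

Let $T$ be the running time, and assume $T\le n^2$. Each step makes at most one query, report or item move. Adding a step counter increases $S$ only by a constant factor. We may therefore assume that there are at most $2^S$ configurations, and that once the random choices are fixed, the next step depends only on the configuration and the answer of the oracle. We set

$$k:=\lfloor\tfrac13\lg(n/S)\rfloor,\qquad L:=2^k,\qquad q:=kLS .$$

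If $k<8$, the claimed bound is $\Omega(n)$. This holds because the identity requires $n$ reports and a single cycle requires $n$ moves. So let $k\ge8$. Then $L\ge12k$, and

$$n\ \ge\ L^3S\ \ge\ 12\,qL. \tag{1}$$

### A.1 The Hard Input

Fix a permutation $\pi_0$ on $n$ **slots**. For each $j\in[1..k]$, it has $\lfloor n/(2k2^j)\rfloor$ **short** cycles of length $2^j$. All remaining slots form one **long** cycle. The long cycle has at least $n/2$ slots, and the short cycles together have at least $n/2-2L\ge n/4$. The input is $\pi:=\lambda^{-1}\circ\pi_0\circ\lambda$ for a uniformly random bijection $\lambda$ from $[1..n]$ to the slots.

Consider a deterministic procedure that makes at most $q$ queries and knows nothing about $\pi$ initially. Each query reveals an arc $x\to\pi(x)$. An element is **touched** if it lies on a revealed arc, so at most $2q$ elements are touched. The revealed arcs form **closed** cycles and **paths**, where an untouched element counts as a path with one element. Given the answers so far, $\lambda$ is uniform among the bijections consistent with the revealed arcs.

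**Lemma 12.** *Let $P$ be a path with $r\le L$ elements. Condition on the answers so far, and on the slots of at most $3q$ elements outside $P$ that include all touched elements outside $P$. Then:*

*(a) The elements of $P$ form an entire cycle of $\pi$ with probability at most $2/k$. This probability is zero unless $r\in\{2,4,\dots,L\}$.*

*(b) The successor of the last element of $P$ is a touched element outside $P$ with probability at most $12q/n$. The same holds for the predecessor of the first element.*

*(c) $P$ lies on the long cycle with probability at least $1/4$.*

*Proof.* A placement maps $P$ to $r$ consecutive free slots of a cycle of $\pi_0$, and is determined by its first slot. All placements have the same number of completions to a bijection, so they are equally likely. There are at most $n$ of them. Each occupied slot excludes at most $r$ placements. By (1), at least $n/2-3qL\ge n/4$ placements lie on the long cycle, which gives (c).

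At most $n/(2k)$ placements lie on cycles of length $r$, and at most $3q$ placements end directly before an occupied slot (or start directly after one). Dividing by $n/4$ gives (a) and (b). ∎

### A.2 Progress Within One Phase

We use a standard tail bound.

**Lemma 13.** *Let $X_1,\dots,X_q\in[0,M]$ be random variables revealed in this order, and let $\mu_i$ be the expectation of $X_i$ given the past. For $u>0$, we have $\sum_iX_i\le2\sum_i\mu_i+Mu$ with probability at least $1-e^{-u}$.*

*Proof.* Since $e^t\le1+2t$ on $[0,1]$, the conditional expectation of $e^{(X_i-2\mu_i)/M}$ is at most one. Hence the product of these terms has expectation at most one, and Markov's inequality applies. ∎

**Lemma 14.** *With probability at least $1-2e^{-4S}$, the short cycles closed by the procedure have total length at most $40LS$.*

*Proof.* We may assume that no query asks for a revealed arc. Each query is then made at one end of a path $P$, and has one of three outcomes: it closes $P$, it *extends* $P$ by an untouched element, or it *joins* $P$ with another path of touched elements.

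Let $J$ count the joins in which the queried path has at most $L$ elements. By Lemma 12(b), Lemma 13 and (1), with probability at least $1-e^{-4S}$,

$$J\ \le\ 24q^2/n+4S\ \le\ 2q/L+4S. \tag{2}$$

Give a query the weight $r$ if its path has $r\in\{2,4,\dots,L\}$ elements, and the weight zero otherwise. Let $W$ be the total weight. To bound $W$, we say that a path keeps its identity when it is extended, whereas a join ends both paths and creates a new one. The positive weights charged to one path are distinct powers of two. They sum to less than twice its final size, and to less than $2L$.

The paths that grow from an untouched element have pairwise disjoint final element sets, so they contribute at most $4q$. Of the paths created by joins, at most $J$ have at most $L$ elements, and the others contribute nothing. If (2) holds, then

$$W\ \le\ 4q+2LJ\ \le\ 8q+8LS .$$

Let $X_i\le L$ be the length of the short cycle closed by query $i$, or zero if there is none. By Lemma 12(a), its conditional expectation is at most $2/k$ times the weight of the query. By Lemma 13, we have $\sum_iX_i\le4W/k+4LS$ with probability at least $1-e^{-4S}$. Together with (2) and $k\ge8$, this is at most $32LS+4LS+4LS=40LS$. ∎

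Suppose now that the procedure also reports elements. At its end, call a path a **guess** if it has at most $L$ elements and contains a reported element.

**Lemma 15.** *The probability that there are at least $16S$ guesses, of which at most one lies on the long cycle, is at most $2\cdot8^{-S}$.*

*Proof.* Fix all answers, which determines the guesses. If there are at least $16S$, choose two disjoint groups of $8S$ guesses each. In the event considered, one of the groups avoids the long cycle completely.

The touched elements and the chosen guesses comprise at most $2q+16S\le3q$ elements. By Lemma 12(c), each chosen guess avoids the long cycle with probability at most $3/4$, whatever the slots of the others are. Hence a group avoids it with probability at most $(3/4)^{8S}\le8^{-S}$. ∎

### A.3 Proof of Theorem 2

By averaging, we can fix the random choices such that the algorithm succeeds with probability at least $1/2$ on our random input. For a direct permuting algorithm, we let every write into a cell $y$ come with a free query for $\pi^{-1}(y)$. There is still at most one query per step.

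From each configuration, the next $q$ steps define a procedure as in Section A.1. By a union bound over all configurations, the probability that one of these procedures violates the bound of Lemma 14, or exhibits the event of Lemma 15, is at most

$$2^S\,(2e^{-4S}+2\cdot8^{-S})\ <\ 1/2 .$$

Fix an input on which the algorithm succeeds and none of these events occurs. Cut the computation into $\lceil T/q\rceil$ **phases** of at most $q$ steps. Closed cycles and guesses refer to the queries made within a single phase.

*Cycle leaders.* Charge each short cycle to the phase that reports its leader. Exactly one reported element lies on the long cycle, so each phase has at most one guess on that cycle. Hence each phase has fewer than $16S$ guesses. A short cycle charged to a phase is either closed in that phase or contains one of its guesses. The cycles charged to one phase therefore have total length at most $40LS+16LS=56LS$.

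*Direct permuting.* Charge each short cycle to the phase that writes its last item. At the start of a phase, the working space holds at most $S$ items. Consider a cycle charged to this phase that has no item among them.

Suppose that the item of a cell $x$ on this cycle was written before the phase. Then the item of $\pi(x)$ has left its cell, and since it is not in the working space, it was written too. Continuing around the cycle, all its items were written before the phase, contradicting the charging. Thus all its items are written during the phase, and the free queries close the cycle. The cycles charged to one phase therefore have total length at most $40LS+LS\le56LS$.

In both cases, all short cycles are charged, so $\lceil T/q\rceil\cdot56LS\ge n/4$. With $q=kLS$ and (1), we obtain

$$T\ \ge\ \frac{kn}{224}-q\ \ge\ \frac{kn}{256}\ =\ \Omega\!\left(n\lg\frac{2n}{S}\right).\qquad\blacksquare$$
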